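\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Unbounded planar flows with bounded data]
{Unbounded solutions of the planar Navier--Stokes equations with bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the large time behavior of solutions to the unforced Navier--Stokes equations in $\R^2$ with bounded initial velocity. These solutions are global and grow at most linearly, and it was an open question whether they always remain bounded. We show that they do not. For a generic smooth datum vanishing at infinity, the velocity at any given point returns arbitrarily close to every vector of $\R^2$. We construct a solution with $\|u(t)\|_\infty\ge\log t$ for all large $t$, and we prove that the logarithmic rate is the optimal one when the initial vorticity lies in $L^{2,\infty}$.

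We also show that bounded data in $L^{4,\infty}$, of any size, give bounded solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Navier--Stokes equations in the whole plane, without external force,
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\Delta u\\
&\dive u=0\\
&u(0)=u_0,
\end{aligned}
\right.
\end{equation}
for initial velocities $u_0$ that are bounded but may have infinite energy. By a solution we always mean the mild solution, defined by
\begin{equation}\label{mild}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\P\dive(u\otimes u)(s)\,ds.
\end{equation}
This rules out the spurious flows $u=\xi(t)$, $p=-\xi'(t)\cdot x$, which are driven by a pressure gradient at infinity. We discuss three questions.

The first is to find conditions on the decay of $u_0$ that keep $u$ bounded for all time. We prove that $u_0\in L^{4,\infty}$ is enough, with no restriction on the size, and that $u(t)\to0$ uniformly if $u_0\in L^4$.

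The second, and the main one, is whether \emph{every} solution stays bounded. The answer is negative. In fact boundedness is the exception, in the sense of Baire, among smooth data that vanish at infinity and have a finite Dirichlet integral. For a generic such datum, every constant vector field is a locally uniform limit point of $u(t)$ as $t\to\infty$.

The third is the rate of growth. We give a smooth bounded datum for which $\|u(t)\|_\infty\ge\log t$ at all large times. For vorticities in $L^{2,\infty}$ we prove an upper bound of order $\log t$ and show that it is attained.

\medskip
Local solutions with bounded data were constructed by Giga, Inui and Matsui \cite{GIM}. Giga, Matsui and Sawada \cite{GMS} proved that in the plane they are global, with a double exponential bound on $\|u(t)\|_\infty$. This was improved to a single exponential by Sawada and Taniuchi \cite{ST} and to a polynomial by Zelik \cite{Ze}. Refining Zelik's method, Gallay \cite{Ga} obtained
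\begin{equation}\label{linear}
\|u(t)\|_\infty\le C\|u_0\|_\infty\bigl(1+\|u_0\|_\infty^2\,t\bigr).
\end{equation}
These works leave open whether any growth actually occurs; see the discussion in \cite{Ga}. To our knowledge no unbounded solution was known.

Bounds that are uniform in time are available under additional assumptions. This is the case when the energy is finite, when the vorticity is integrable \cite{GW}, or when $u_0$ belongs to suitable scale-invariant Besov spaces \cite{GP}. All these classes correspond to a decay of about $|x|^{-1}$, whereas $L^{4,\infty}$ allows $|x|^{-1/2}$. For flows that are periodic in one direction, a setting studied by Afendikov and Mielke \cite{AM}, Gallay and Slijep\v cevi\'c \cite{GS} proved that all solutions stay bounded. Our results show that their theorem does not extend to the plane.

\medskip
Our method comes from the paper of Bjorland, Brandolese, Iftimie and Schonbek \cite[Lemma 4.2 and Theorem 4.7]{BBIS} on the stability of small steady flows in $\R^3$. There the datum is cut at a suitable height into a part of finite energy and a small tail. An energy estimate shows that the first part is eventually forgotten, however large it is, so that only the tail matters at large times. Splittings of this kind go back to Calder\'on \cite{Cal}, and were used for related purposes in \cite{GP,GIP}.

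We apply this scheme with a tail that is small in $L^\infty$, rather than in a scale-invariant norm. It then works in two directions. If the tail is light enough, cutting at the height $t^{-1/2}$ gives a uniform bound. On the other hand, whatever a small and very spread out tail does on its own at a late time, it still does in the presence of an arbitrary flow of finite energy. To obtain unbounded solutions it thus suffices to find small data that later produce a large velocity at one point.

We find them by nesting vortices. A circular vortex with compactly supported velocity, placed in a region where the fluid rotates rigidly, is simply carried along. Its own core can rotate rigidly and carry a smaller vortex, and so on. The innermost center then moves on an epicycle, and its velocity is a sum of $N$ rotating vectors of equal length. We arrange for these vectors to alternate at time $0$ and to be aligned at time $T$. Placing compactly supported vortices in rigidly moving parts of an Euler flow is a known device, used in \cite{CF,EPT} to construct quasi-periodic solutions. What we add is its iteration over many scales as a mechanism of amplification, together with the control of the viscous error.

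\medskip
The rest of this section fixes the notation and recalls two classical results. Section 2 contains the energy argument and the uniform bounds. In Section 3 we build the nested vortices and describe the generic pointwise behavior. Section 4 deals with the rate of growth.

\subsection{Notations}

\subsubsection{Function spaces}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$ and $\mes$ for the Lebesgue measure. The space $L^{p,\infty}$ is defined by the quasi-norm $\sup_{R>0}R\mes\{|f|>R\}^{1/p}$. As in \cite{BBIS}, the tail of a function is measured by
\[
A_p(f)=\limsup_{R\to0}R\mes\{|f|>R\}^{\frac1p},
\]
which vanishes if $f\in L^p$.

We denote by $L^\infty_\sigma$ the bounded divergence-free vector fields, and by $C^\infty_{c,\sigma}$ those that are smooth and compactly supported. Let $\X_0$ be the closure of $C^\infty_{c,\sigma}$ in $L^\infty$. Let $\X$ be its completion for the family of norms $\|f\|_\infty+\|\nabla f\|_{H^m}$, $m\in\mathbb N$. The elements of the Fr\'echet space $\X$ are smooth, tend to zero at infinity with all their derivatives, and have a finite Dirichlet integral.

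The following statement collects results of \cite{GIM,GMS,Ga}.

\begin{proposition}\label{cauchy}
Let $u_0\in L^\infty_\sigma$. Equation \eqref{mild} has a unique solution in $L^\infty_{\rm loc}([0,\infty);L^\infty)$, and this solution satisfies \eqref{linear}. It is smooth for $t>0$. Its gradient is bounded on $[\delta,T]\times\R^2$ for $0<\delta<T$, and also for $\delta=0$ if $\nabla u_0\in L^\infty$. Moreover there is an absolute constant $c_*>0$ such that
\begin{equation}\label{local}
\|u(t)\|_\infty+\sqrt t\,\|\nabla u(t)\|_\infty\le C\|u_0\|_\infty\qquad\text{for }0<t\le c_*\|u_0\|_\infty^{-2}.
\end{equation}
\end{proposition}

Given such a solution, let $\Sigma(t,s)$ be the evolution operator of the linear equation $\partial_t\theta+u\cdot\nabla\theta=\Delta\theta$. The vorticity $\omega=\curl u$ satisfies $\omega(t)=\Sigma(t,s)\omega(s)$ for $0<s<t$, and for $s=0$ if $\nabla u_0\in L^\infty$. We use Nash's estimate \cite{Nash}, see also \cite{CL}.

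\begin{proposition}\label{nash}
For $1\le p\le q\le\infty$ and with a constant independent of $u$,
\[
\|\Sigma(t,s)\theta\|_q\le C(t-s)^{\frac1q-\frac1p}\|\theta\|_p.
\]
\end{proposition}

\subsubsection{Other notations}
The letters $c$ and $C$ stand for positive absolute constants that may change from line to line; other dependences are displayed. We set $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $(\dive(a\otimes b))_i=\sum_j\partial_j(a_ib_j)$. The Leray projector is denoted by $\P$. The kernel $K_t$ of $e^{t\Delta}\P\dive$ satisfies (see \cite[Chapter 11]{Lem})
\begin{equation}\label{kernel}
|K_t(x)|\le C(\sqrt t+|x|)^{-3},\qquad\text{hence}\qquad\|K_t\|_1\le Ct^{-\frac12}.
\end{equation}
If $h\in L^\infty_\sigma$ has a bounded curl, then $\Delta h=\nabla^\perp\curl h$, so that
\begin{equation}\label{BS}
h=e^{r\Delta}h-\int_0^r\nabla^\perp e^{\sigma\Delta}\curl h\,d\sigma\qquad\text{for all }r>0.
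\end{equation}

\section{Solutions with data in weak $L^p$ spaces}

Our first theorem bounds the velocity at time $t$ by the energy that the datum carries above the height $t^{-1/2}$.

\begin{theorem}\label{theoB}
There are absolute constants $c,C>0$ such that, for all $u_0\in L^\infty_\sigma$ and $t>0$,
\begin{equation}\label{height}
\|u(t)\|_\infty^2\le\frac Ct\Bigl(1+\int_{\{|u_0|>c/\sqrt t\}}|u_0|^2\Bigr).
\end{equation}
This has the following consequences.
\begin{itemize}
\item One has $\limsup_{t\to\infty}\|u(t)\|_\infty\le CA_4(u_0)^2$. In particular $u$ is bounded if $u_0\in L^{4,\infty}$, and $\|u(t)\|_\infty\to0$ if $u_0\in L^4$.
\item If $u_0\in L^{p,\infty}$ with $2<p<\infty$, then $\|u(t)\|_\infty=O(t^{\frac p4-1})$ as $t\to\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
The first item is a planar counterpart of the estimate of $\limsup\|u(t)\|_{L^{3,\infty}}$ in \cite[Theorem 4.7]{BBIS}. Here the tail need not be small, and it may be much heavier than scaling would suggest. The second item improves the rate in \eqref{linear} for $p<8$.
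\end{remark}

The proof needs two ingredients. The first is a decomposition by height in which both parts are divergence-free. We cannot cut first and project afterwards, since $\P$ is unbounded on $L^\infty$. Instead we apply the Lipschitz truncation of Acerbi and Fusco \cite{AF} to the stream function; see \cite{BDF} for solenoidal truncations in general.

\begin{lemma}\label{decomp}
Let $u_0\in L^\infty_\sigma$ and $R>0$, and assume that $J=\int_{\{|u_0|>R/2\}}|u_0|^2$ is finite. Then $u_0=f+g$ with $f,g\in L^\infty_\sigma$ and, for an absolute constant $C_1$,
\[
\|f\|_2^2\le C_1J,\qquad\|g\|_\infty\le C_1R.
\]
\end{lemma}

\begin{proof}
Write $u_0=\nabla^\perp\psi$ with $\psi$ Lipschitz. Let $\mathcal Mu_0$ be the Hardy--Littlewood maximal function of $|u_0|$, and let $Y=\{\mathcal Mu_0\le R\}$. The weak type inequality gives
\[
\mes(Y^c)\le CR^{-1}\int_{\{|u_0|>R/2\}}|u_0|\le CR^{-2}J.
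\]
By the classical pointwise inequality
\[
|\psi(x)-\psi(y)|\le C|x-y|\bigl(\mathcal Mu_0(x)+\mathcal Mu_0(y)\bigr),
\]
the restriction of $\psi$ to $Y$ is $CR$-Lipschitz. Extend it to a $CR$-Lipschitz function $\tilde\psi$ on $\R^2$, and set $g=\nabla^\perp\tilde\psi$ and $f=u_0-g$. Then $f=0$ almost everywhere on $Y$, so
\[
\|f\|_2^2\le2\int_{Y^c}|u_0|^2+CR^2\mes(Y^c)\le2J+CR^2\mes(Y^c)\le CJ.\qedhere
\]
\end{proof}

The second ingredient says that a perturbation of finite energy is forgotten. With a view to Section 3, we allow the reference flow to be only an approximate solution.

\begin{proposition}\label{forget}
Let $T>0$ and $F\in L^\infty(0,T;L^2\cap L^\infty)$. Let $w$ be a bounded divergence-free field on $[0,T]\times\R^2$, with $\nabla w$ bounded on $[\delta,T]\times\R^2$ for every $\delta>0$, such that
\begin{equation}\label{approx}
w(t)=e^{t\Delta}w_0-\int_0^te^{(t-s)\Delta}\P\dive(w\otimes w-F)(s)\,ds.
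\end{equation}
Let $u$ be the solution with datum $w_0+f$, where $f\in L^2\cap L^\infty_\sigma$. Set
\begin{gather*}
\gamma(t)=\min\bigl(\|w(t)\|_\infty^2,\|\nabla w(t)\|_\infty\bigr),\qquad G=\sup_{T/4\le t\le T}\|\nabla w(t)\|_\infty,\\
\E^2=\exp\Bigl(2\int_0^T\gamma\,dt\Bigr)\Bigl(\|f\|_2^2+2\int_0^T\|F\|_2^2\,dt\Bigr).
\end{gather*}
Then
\begin{equation}\label{forgot}
\|u(T)-w(T)\|_\infty^2\le C\E\Bigl(\frac\E T+G\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The difference $z=u-w$ solves
\[
z(t)=e^{t\Delta}f-\int_0^te^{(t-s)\Delta}\P\dive(z\otimes u+w\otimes z+F)(s)\,ds.
\]
This is a linear equation for $z$ with bounded coefficients $u$ and $w$. By \eqref{kernel}, it has a solution in $L^\infty(0,T;L^2\cap L^\infty)$ and at most one bounded solution. Hence $z\in L^\infty(0,T;L^2)$. Thus $z$ solves the Stokes system with datum in $L^2$ and a force that is the divergence of a tensor in $L^2((0,T)\times\R^2)$. It follows that $z\in C([0,T];L^2)\cap L^2(0,T;H^1)$ and that the energy equality holds. Since $\dive u=0$, it reads
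\[
\frac12\frac d{dt}\|z\|_2^2+\|\nabla z\|_2^2=\int(w\otimes z+F):\nabla z.
\]
The term containing $w$ is at most $\|w\|_\infty\|z\|_2\|\nabla z\|_2$. After an integration by parts, it is also at most $\|\nabla w\|_\infty\|z\|_2^2$. Therefore
\[
\frac d{dt}\|z\|_2^2+\|\nabla z\|_2^2\le2\gamma\|z\|_2^2+2\|F\|_2^2,
\]
and Gronwall's lemma gives $\|z(T)\|_2^2+\int_0^T\|\nabla z\|_2^2\,dt\le\E^2$.

Consequently there is $s\in[T/4,T/2]$ with $\|\nabla z(s)\|_2^2\le4\E^2/T$. We write
\[
\omega(T)=\Sigma(T,s)\curl z(s)+\Sigma(T,s)\curl w(s)
\]
and apply Proposition \ref{nash} with $q=\infty$, taking $p=2$ for the first term and $p=\infty$ for the second. This bounds $\|\omega(T)\|_\infty$, and hence $\|\curl z(T)\|_\infty$, by $C(\E/T+G)$. Finally, \eqref{BS} yields
\[
\|z(T)\|_\infty\le Cr^{-\frac12}\|z(T)\|_2+Cr^{\frac12}\|\curl z(T)\|_\infty,
\]
and optimizing in $r$ gives \eqref{forgot}.
\end{proof}

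\begin{proof}[Proof of Theorem \ref{theoB}]
Fix $t>0$ and define $R$ by $C_1R=\sqrt{c_*/t}$. We may assume that the integral $J$ of Lemma \ref{decomp} is finite, and we write $u_0=f+g$ accordingly. Let $w$ be the solution with datum $g$. By \eqref{local}, we have $\|w(s)\|_\infty\le Ct^{-1/2}$ for $s\le t$, and $\|\nabla w(s)\|_\infty\le C/t$ for $t/4\le s\le t$. We apply Proposition \ref{forget} with $T=t$ and $F=0$. Here $\E^2\le CJ$ and $G\le C/t$, so $\|u(t)-w(t)\|_\infty^2\le C(1+J)/t$. This proves \eqref{height}.

Now let $p>2$ and $A>A_p(u_0)$. There is $R_0>0$ such that $\mes\{|u_0|>s\}\le A^ps^{-p}$ for $s\le R_0$. Integrating the distribution function, we find for $R\le R_0$
\[
\int_{\{|u_0|>R\}}|u_0|^2\le\|u_0\|_\infty^2\mes\{|u_0|>R_0\}+\frac p{p-2}A^pR^{2-p}.
\]
Both items follow by inserting this in \eqref{height}, with $R=c/\sqrt t$.
\end{proof}

\section{Pointwise behavior of generic solutions}

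The data in $\X_0$ tend to zero at infinity, so $e^{t\Delta}u_0\to0$ uniformly for all of them. By Theorem \ref{theoB}, the same is true of $u(t)$ for a dense set of data. The typical behavior is quite different.

\begin{theorem}\label{theoG}
Let $X$ be either $\X_0$ or $\X$. There is a dense $G_\delta$ subset of $X$ all of whose elements $u_0$ have the following properties.
\begin{itemize}
\item For every $\xi\in\R^2$ there are times $t_m\to\infty$ such that $u(t_m)\to\xi$ uniformly on compact sets.
\item In particular, $\limsup_{t\to\infty}|u(t,x)|=\infty$ for every $x\in\R^2$.
\end{itemize}
\end{theorem}

\begin{remark}
Since the set is dense, it contains arbitrarily small data. The fluid at rest is therefore unstable in the uniform norm. Note that for $u_0\in\X$ the vorticity is $O(t^{-1/2})$ uniformly, by Proposition \ref{nash}. The growth of the velocity is not accompanied by any growth of the vorticity.
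\end{remark}

\begin{remark}
Data with structure at infinitely many large scales are known to produce complicated asymptotics; see \cite{VZ} for the heat equation and other models with bounded data, and \cite{CDW} for rescaled small solutions of the Navier--Stokes equations. In those works the limiting states are not larger than the datum, up to a constant factor. Theorem \ref{theoG} requires in addition a nonlinear amplification by arbitrarily large factors.
\end{remark}

We begin with the construction of the nested vortices. We identify $\R^2$ with $\C$, so that $x^\perp=ix$. There are three parameters: a speed $v>0$, a time $T>0$ and an integer $N\ge1$. For $0\le k\le N$ we set
\[
\Omega_k=(-5)^k\frac\pi{2T},\qquad\rho_k=\frac{5v}{|\Omega_k|}=\frac{10\,vT}{5^k\pi},\qquad\zeta_k(t)=\sum_{j<k}\rho_{j+1}e^{i\Omega_jt}.
\]
Let also $\Omega_{-1}=0$ and $a_k=\Omega_k-\Omega_{k-1}$, so that $|a_k|\rho_k\le6v$. The discs $D_k(t)=B(\zeta_k(t),\rho_k)$ are nested at all times. Indeed $|\zeta_{j+1}-\zeta_j|=\rho_{j+1}=\rho_j/5$, whence
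\begin{equation}\label{nested}
D_k(t)\subset B\bigl(\zeta_j(t),\tfrac25\rho_j\bigr)\qquad\text{for }j<k.
\end{equation}
The centers move with velocity
\begin{equation}\label{epi}
\dot\zeta_k(t)=iv\sum_{j<k}(-1)^je^{i\Omega_jt}.
\end{equation}
At $t=0$ this sum alternates. Since $-5\equiv-1\pmod4$, we have $e^{i\Omega_jT}=(-1)^ji$, so at $t=T$ all its terms are equal. Thus
\begin{equation}\label{align}
|\dot\zeta_k(0)|\le v\quad\text{for all }k,\qquad\dot\zeta_N(T)=-Nv.
\end{equation}

Consider the rigid rotations $L_k(t,x)=ia_k(x-\zeta_k(t))$. We claim that
\begin{equation}\label{rigid}
\sum_{j<k}L_j(t,x)=\dot\zeta_k(t)+i\Omega_{k-1}(x-\zeta_k(t)),\qquad0\le k\le N.
\end{equation}
For $k=0$ both sides vanish. Adding $L_k$ to the right-hand side gives $\dot\zeta_k+i\Omega_k(x-\zeta_k)$. This equals $\dot\zeta_{k+1}+i\Omega_k(x-\zeta_{k+1})$, because $\dot\zeta_{k+1}-\dot\zeta_k=i\Omega_k(\zeta_{k+1}-\zeta_k)$. The claim follows by induction.

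Fix a smooth function $\vartheta\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We define
\[
V_k^0(y)=ia_k\,\vartheta\Bigl(\frac{|y|}{\rho_k}\Bigr)y,\qquad V_k(t,x)=(e^{t\Delta}V_k^0)(x-\zeta_k(t)),
\]
and
\[
w=\sum_{k=0}^{N-1}V_k,\qquad U=w(0)\in C^\infty_{c,\sigma}.
\]
The effect of viscosity on the smallest vortex is measured by
\[
\kappa=\frac{\rho_N^2}T=\frac{100\,v^2T}{25^N\pi^2}.
\]

\begin{lemma}\label{vortices}
The fields $U$ and $w$ have the following properties.
\begin{enumerate}
\item[(i)] $U$ is supported in $\overline{B(0,\rho_0)}$ and $\|U\|_\infty\le8v$. If $k\le N-1$ is the largest index such that $x\in D_k(0)$, then $|\nabla U(x)|\le Cv/\rho_k$. Moreover $\|\nabla U\|_2\le Cv\sqrt N$ and, for $m\ge1$,
\[
\|\nabla^mU\|_\infty+\|\nabla^{m+1}U\|_2\le C(m)\,v\rho_N^{-m}.
\]
\item[(ii)] $\|\nabla w(t)\|_\infty\le C5^N/T$ for all $t\ge0$.
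\item[(iii)] If $\kappa\ge1$, then $w$ satisfies \eqref{approx} on $[0,T]$ with a bounded $F$, and for $0\le t\le T$
\[
\|F(t)\|_2\le CNv^2\rho_0e^{-c\kappa},\qquad|w(t,\zeta_N(t))-\dot\zeta_N(t)|\le CNve^{-c\kappa}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ and $k$ be as in (i). At time $0$ and at the point $x$, we have $V_j=0$ for $j>k$, and $V_j=L_j$ for $j<k$ by \eqref{nested}. So \eqref{rigid} gives
\[
U(x)=\dot\zeta_k(0)+i\Omega_{k-1}(x-\zeta_k(0))+V_k(0,x).
\]
By \eqref{align}, these three terms are bounded by $v$, $v$ and $6v$. The remaining assertions in (i) and (ii) follow from $\|\nabla^mV_j(t)\|_\infty\le C(m)v\rho_j^{-m}$ by summing geometric series. For the Dirichlet integral, each of the $N$ values of $k$ contributes at most $Cv^2$.

We turn to (iii). Since $\partial_tV_k-\Delta V_k=-\dot\zeta_k\cdot\nabla V_k$,
\[
\partial_tw-\Delta w+w\cdot\nabla w=\sum_k\Bigl\{V_k\cdot\nabla V_k+\Bigl(\sum_{j<k}V_j-\dot\zeta_k\Bigr)\cdot\nabla V_k+V_k\cdot\nabla\sum_{j<k}V_j\Bigr\}.
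\]
We substitute $V_j=L_j+E_j$ in the inner sums. The fields $E_j$ are divergence-free, and they contribute $\dive F$, where
\[
F=\sum_{j<k}(V_k\otimes E_j+E_j\otimes V_k).
\]
To compute the other terms, put $y=x-\zeta_k(t)$. The heat flow preserves circular symmetry, so $V_k=ih_k(t,|y|)\,y$ with $h_k$ real and rapidly decreasing. For such a field $(y^\perp\cdot\nabla)V_k=iV_k=-h_ky$. By \eqref{rigid}, what remains of the $k$-th brace is
\[
V_k\cdot\nabla V_k+\Omega_{k-1}\bigl((y^\perp\cdot\nabla)V_k+iV_k\bigr)=-(h_k^2+2\Omega_{k-1}h_k)\,y.
\]
This is the gradient of a rapidly decreasing radial function of $y$. Applying $\P$ and Duhamel's formula, we obtain \eqref{approx}.

It remains to estimate $F$. Fix $j\le N-1$ and $0<t\le T$, so that $t\le\rho_j^2$, and put now $y=x-\zeta_j(t)$. Linear functions are invariant under the heat flow. Hence $E_j$ is the heat evolution of $V_j^0(y)-ia_jy$, a field that vanishes for $|y|\le\rho_j/2$ and is bounded by $|a_j||y|$. If $|y|\le\frac9{20}\rho_j$ and $|y'|\ge\rho_j/2$, then $|y-y'|\ge\rho_j/20$ and $|y'|\le10|y-y'|$. It follows that
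\begin{equation}\label{inner}
|E_j|\le10|a_j|\int_{|s|\ge\rho_j/20}\frac{|s|}{4\pi t}e^{-\frac{|s|^2}{4t}}\,ds\le Cve^{-c\rho_j^2/t}\qquad\text{for }|y|\le\tfrac9{20}\rho_j.
\end{equation}
If $|y|\ge\frac9{20}\rho_j$, then $|E_j|\le|V_j|+|L_j|\le Cv|y|/\rho_j$. In this case, for $k>j$, the distance from $x$ to $D_k(t)$ is at least $|y|/9$ by \eqref{nested}. Therefore $|V_k|\le6v\exp(-|y|^2/(324t))$. Using $|V_k|\le6v$ in the first region, we conclude that $|E_j||V_k|$ is bounded and that
\[
\bigl\||E_j||V_k|\bigr\|_2\le Cv^2\rho_je^{-c\rho_j^2/t}\le Cv^2\rho_je^{-c\kappa}\qquad\text{for }j<k.
\]
Summing over $j$ and $k$ gives the bound on $F$. Finally, \eqref{rigid} with $k=N$ shows that $w(t,\zeta_N)-\dot\zeta_N=\sum_{j<N}E_j(t,\zeta_N)$. By \eqref{nested}, the estimate \eqref{inner} applies to each of these terms.
\end{proof}

We now combine this lemma with Proposition \ref{forget}. The resulting estimate is the key to all our lower bounds.

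\begin{proposition}\label{key}
There are absolute constants $c,C>0$ with the following property. Assume that $\kappa\ge1$. Let $u$ be the solution with datum $U+f$, where $f\in L^2\cap L^\infty_\sigma$, and set $\delta=\|f\|_2+e^{-c\kappa}$. Then, for $T/2\le t\le T$ and $x\in\R^2$,
\begin{equation}\label{keyest}
|u(t,x)-\dot\zeta_N(t)|\le\frac{e^{C5^N}}{\sqrt T}\bigl(\delta+\sqrt\delta\bigr)+\frac{C5^N}T|x-\zeta_N(t)|+CNve^{-c\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
We apply Proposition \ref{forget} on $[0,t]$. By Lemma \ref{vortices} (ii), we have $\int_0^t\gamma\le C5^N$ and $G\le C5^N/T$. Since $v^2\rho_0\sqrt T=\frac{10}\pi(v^2T)^{3/2}\le125^N\kappa^{3/2}$, part (iii) of the lemma gives
\[
\Bigl(\int_0^T\|F\|_2^2\,ds\Bigr)^{\frac12}\le CN125^N\kappa^{\frac32}e^{-c\kappa}\le e^{C5^N}e^{-c\kappa/2}.
\]
After renaming the constants, we get $\E\le e^{C5^N}\delta$. By \eqref{forgot}, $\|u(t)-w(t)\|_\infty$ is then bounded by the first term on the right of \eqref{keyest}. The other two terms bound $|w(t,x)-\dot\zeta_N(t)|$, by Lemma \ref{vortices} (ii) and (iii).
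\end{proof}

We also need continuity with respect to the data on bounded time intervals. The weighted version will serve in Section 4.

\begin{lemma}\label{cont}
Let $u$ and $\tilde u$ be solutions whose data are bounded by $M$. Let $x_0\in\R^2$, $\theta\in\{0,\frac12\}$, and set $\|h\|_*=\|(1+|\cdot-x_0|)^{-\theta}h\|_\infty$. Then, for every $T>0$,
\[
\sup_{0<t\le T}\|u(t)-\tilde u(t)\|_*\le C(M,T)\|u_0-\tilde u_0\|_*.
\]
\end{lemma}

\begin{proof}
By \eqref{linear}, both solutions are bounded on $[0,T]$ in terms of $M$ and $T$. For any kernel $K$ one has $\|K*h\|_*\le\|(1+|\cdot|)^\theta K\|_1\|h\|_*$. For $t\le T$, this weighted $L^1$ norm is at most $C(T)$ for the heat kernel, and at most $C(T)t^{-1/2}$ for $K_t$, by \eqref{kernel}. So $z=u-\tilde u$ satisfies
\[
\|z(t)\|_*\le C(T)\|z(0)\|_*+C(M,T)\int_0^t(t-s)^{-\frac12}\|z(s)\|_*\,ds,
\]
and we conclude with the singular Gronwall lemma.
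\end{proof}

\begin{proof}[Proof of Theorem \ref{theoG}]
For $\xi\in\mathbb Q^2\setminus\{0\}$ and $m\ge1$, let $O_{\xi,m}$ be the set of all $u_0\in X$ such that
\[
\sup_{|x|\le m}|u(t,x)-\xi|<\frac1m\qquad\text{for some }t>m.
\]
This set is open, by Lemma \ref{cont} with $\theta=0$. Let us show that it is dense.

It is enough to approximate a given $f\in C^\infty_{c,\sigma}$ in a given norm $\|\cdot\|_\infty+\|\nabla\cdot\|_{H^s}$, with a given error $\varepsilon>0$. We take $v=|\xi|/N$. By Lemma \ref{vortices} (i),
\[
\|U\|_\infty+\|\nabla U\|_2\le C|\xi|N^{-\frac12},
\]
and we fix $N$ so that this is less than $\varepsilon/2$. We then let $T\to\infty$. Both $\rho_N$ and $\kappa$ tend to infinity, so the $L^2$ norms of the higher derivatives of $U$ tend to zero. Thus $\|U\|_\infty+\|\nabla U\|_{H^s}<\varepsilon$ for large $T$.

Let $\widetilde U$ be the image of the vector field $U$ under the rigid motion that sends the point $\zeta_N(T)$ to the origin and the vector $-Nv$ to $\xi$. Let $u$ be the solution with datum $f+\widetilde U$. The equations and $\|f\|_2$ are invariant under rigid motions. So \eqref{align} and \eqref{keyest} give, with $\delta\le\|f\|_2+1$,
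\[
\sup_{|x|\le m}|u(T,x)-\xi|\le\frac{e^{C5^N}}{\sqrt T}\bigl(\delta+\sqrt\delta\bigr)+\frac{C5^Nm}T+C|\xi|e^{-c\kappa}.
\]
The right-hand side tends to zero as $T\to\infty$. Hence $f+\widetilde U\in O_{\xi,m}$ for large $T$, which proves the density.

By Baire's theorem, the intersection of the countably many sets $O_{\xi,m}$ is a dense $G_\delta$. Let $u_0$ belong to it and let $\xi\in\R^2$. Choose nonzero rational vectors $\xi_m\to\xi$. The times $t_m>m$ given by $u_0\in O_{\xi_m,m}$ have the required property. The second item follows from the first.
\end{proof}

\section{Growth rate of the uniform norm}

The solutions of Theorem \ref{theoG} are large only along a sequence of times. The next theorem gives solutions that are large at all late times, at an explicit rate.

\begin{theorem}\label{theoL}
Let $0<\beta\le1$. There is a smooth divergence-free field $u_0$, bounded together with all its derivatives, such that
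\[
\|u(t)\|_\infty\ge(\log t)^\beta\qquad\text{for all large }t.
\]
If $\beta<1$, then $u_0$ can be chosen to tend to zero at infinity.
\end{theorem}

For vorticities in $L^{2,\infty}$, that is, for a decay like $|x|^{-1}$ of the vorticity, the logarithm is the exact order of the largest possible growth. As in Theorem \ref{theoB}, only the tail of the datum enters the estimate.

\begin{theorem}\label{theoS}
Consider data $u_0\in L^\infty_\sigma$ with $\nabla u_0\in L^\infty$ and $\omega_0=\curl u_0\in L^{2,\infty}$. There are absolute constants $c,C>0$ such that:
\begin{itemize}
\item for every such datum, $\displaystyle\limsup_{t\to\infty}\frac{\|u(t)\|_\infty}{\log t}\le CA_2(\omega_0)$;
\item for every $A>0$ there is such a datum with $A_2(\omega_0)=A$ and $\displaystyle\limsup_{t\to\infty}\frac{\|u(t)\|_\infty}{\log t}\ge cA$.
\end{itemize}
\end{theorem}

\begin{remark}
Two questions are not settled here. For general bounded data, we do not know where the largest possible growth lies between $\log t$ and the bound $t$ of \eqref{linear}. We also do not know whether data in $L^p$ with $4<p<\infty$ can give unbounded solutions.
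\end{remark}

\begin{proof}[Proof of Theorem \ref{theoL}]
For a large integer $n$, we use the construction of Section 3 with
\[
T=n,\qquad v=v_n=7(\log n)^{\beta-1},\qquad N=\max\{k\colon5^{4k}\le n\}.
\]
Call $U_n$ the resulting datum and $u^n$ the solution that starts from it. We have
\[
5^N\le n^{\frac14},\qquad\rho_0\le23n,\qquad\rho_N\ge\frac{cn^{3/4}}{\log n},\qquad\kappa\ge\frac{c\sqrt n}{(\log n)^2}.
\]
In particular $\kappa/5^N\to\infty$. So the right-hand side of \eqref{keyest}, with $f=0$ and $x=\zeta_N(t)$, tends to zero as $n\to\infty$. For $n-1\le t\le n$, formulas \eqref{epi} and \eqref{align} give $|\dot\zeta_N(t)+Nv_n|\le Cv_n5^N/n$, which also tends to zero. Moreover $N\ge\frac{\log n}{4\log5}-1$, and $4\log5<7$. Since $\zeta_N(t)\in B(0,\rho_0)$, there is $n_0\ge3$ such that
\begin{equation}\label{block}
\sup_{|x|\le23n}|u^n(t,x)|\ge(\log n)^\beta+1\qquad\text{for }n\ge n_0\text{ and }n-1\le t\le n.
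\end{equation}
By Lemma \ref{vortices} (i), the field $U_n$ is supported in $\overline{B(0,23n)}$ and $\|U_n\|_\infty\le8v_n\le56$. Its derivatives of any given order are bounded uniformly in $n$.

We now superpose these data. By Lemma \ref{cont} with $\theta=\frac12$, there is $\ell_n>23n$ with the following property: if two data are bounded by $56$ and coincide on a disc $B(x_0,\ell_n)$, then their solutions differ by at most $1$ for $t\le n$ and $|x-x_0|\le23n$. Choose points $x_n$ such that the discs $B(x_n,\ell_n)$ are pairwise disjoint. For a set $I$ of integers $n\ge n_0$, define
\begin{equation}\label{sum}
u_0=\sum_{n\in I}U_n(\cdot-x_n).
\end{equation}
This field is smooth, divergence-free and bounded by $56$, and all its derivatives are bounded. If $\beta<1$, it tends to zero at infinity because $v_n\to0$. For $n\in I$ it coincides with $U_n(\cdot-x_n)$ on $B(x_n,\ell_n)$. Hence \eqref{block} implies
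\begin{equation}\label{lower}
\|u(t)\|_\infty\ge(\log n)^\beta\ge(\log t)^\beta\qquad\text{for }n\in I\text{ and }n-1\le t\le n.
\end{equation}
Taking for $I$ the set of all integers $n\ge n_0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoS}]
We start with the upper bound. Let $A>A_2(\omega_0)$, and choose $R_0>0$ such that $R\mes\{|\omega_0|>R\}^{1/2}\le A$ for $R\le R_0$. As in \cite[Lemma 4.2]{BBIS}, we cut at this height:
\[
\omega_0=f_0+g_0,\qquad f_0=\omega_0\mathbf 1_{\{|\omega_0|>R_0\}}\in L^1,\qquad\|g_0\|_{L^{2,\infty}}\le A.
\]
Then $\omega(t)=f(t)+g(t)$, where $f(t)=\Sigma(t,0)f_0$ and $g(t)=\Sigma(t,0)g_0$. Proposition \ref{nash} and real interpolation give
\[
\|f(t)\|_1+t\|f(t)\|_\infty\le C\|f_0\|_1,\qquad\|g(t)\|_{L^{2,\infty}}+\sqrt t\,\|g(t)\|_\infty\le CA.
\]
The usual heat kernel estimates then yield, for all $\sigma>0$,
\[
\|\nabla e^{\sigma\Delta}\omega(t)\|_\infty\le C\|f_0\|_1\min\bigl(\sigma^{-\frac12}t^{-1},\sigma^{-\frac32}\bigr)+CA\min\bigl(\sigma^{-\frac12}t^{-\frac12},\sigma^{-1}\bigr).
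\]
Let $t\ge1$ and $r=t^6$. Integrating this bound in \eqref{BS}, we obtain
\[
\|u(t)-e^{r\Delta}u(t)\|_\infty\le C\|f_0\|_1t^{-\frac12}+CA(1+\log t).
\]
On the other hand, \eqref{mild}, \eqref{kernel} and \eqref{linear} show that
\[
\|e^{r\Delta}u(t)\|_\infty\le\|u_0\|_\infty+Cr^{-\frac12}\int_0^t\|u(s)\|_\infty^2\,ds\le C(u_0).
\]
Dividing by $\log t$ and letting $t\to\infty$, and then $A\to A_2(\omega_0)$, proves the first item.

For the second item we use the datum \eqref{sum} with $\beta=1$, so that $v_n=7$. We take an infinite set $I$ so sparse that the radius $\rho_N$ attached to any of its elements exceeds the radius $\rho_0$ attached to the preceding one. Consider the translated discs $D_k(0)$, $k\le N-1$, for all $n\in I$. When their radii are listed in increasing order, each is at least five times the previous one. By Lemma \ref{vortices} (i), the set $\{|\omega_0|>R\}$ is contained in the union of those discs whose radius is less than $C/R$. Its measure is therefore at most $CR^{-2}$. So $\omega_0\in L^{2,\infty}$ and $A_2(\omega_0)\le C$.

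By \eqref{lower}, we have $\limsup_{t\to\infty}\|u(t)\|_\infty/\log t\ge1$. The first item then shows that $A_2(\omega_0)>0$. Under the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, both this upper limit and $A_2(\omega_0)$ are multiplied by $\lambda$. A suitable choice of $\lambda$ gives any prescribed value $A>0$, and the proof is complete.
\end{proof}

\end{document}
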